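\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{classical}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rbar}{\overline{r}_{\m}}
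\newcommand{\rhobar}{\overline{\rho}_{\m}}
\renewcommand{\H}{\mathrm{H}}

\begin{document}

\title{Companion forms of irregular weight on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue in every rank of the weight one case of Serre's conjecture. We work on Harris--Taylor Shimura varieties of signature $(1,n-1)$, $n\ge 3$, at a split prime. The weights are holomorphic, lie in the Fontaine--Laffaille range, have two equal Hodge--Tate weights, and satisfy a mild gap condition. We show that the local Galois representation of a generic non-Eisenstein mod $p$ eigenform of such a weight has a crystalline lift with the same irregular Hodge--Tate weights. The form need not be ordinary or liftable. In a slightly smaller range we prove the converse: an eigensystem occurring in one explicit regular weight has a companion form of irregular weight whenever such a lift exists. The method uses prismatic $F$-gauges and no automorphy lifting theorem. It also proves the modularity of the generic Serre weights that come from Wach lattices.
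\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For modular forms, the most delicate case of the weight part of Serre's conjecture is weight one. A mod $p$ form of this weight may have no lift to characteristic $0$, and no local system corresponds to its weight. The answer in this case is our model.

\begin{classical}[\cite{Gro90}, \cite{CV92}, \cite{Edi92}]
Let $p$ be odd, and consider a mod $p$ eigensystem of level prime to $p$ with irreducible Galois representation. It occurs in weight one if and only if it occurs in weight $p$ and its Galois representation is unramified at $p$.
\end{classical}

To be unramified is to have a crystalline lift with Hodge--Tate weights $(0,0)$. In general a weight is called \emph{irregular} if two of its Hodge--Tate weights coincide, and one would like to know which eigensystems occur in such a weight. For Hilbert modular forms there is a conjectural answer \cite{DS23}, and for results on local-global compatibility see \cite{ERX17}, \cite{DW20}, \cite{PW26}. For $\mathrm{GSp}_4$, Calegari and Geraghty \cite{CG20} treat ordinary forms by a doubling argument with Hecke operators at $p$. Congruences for irregular Picard modular forms are constructed in \cite{Ort26a} and \cite{Son26}.

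Our starting point is \cite[\S 7.3]{Ort26a}. There Ortiz uses a theta linkage map to move an irregular form on $U(2,1)$ to a regular Serre weight. He points out that the expected crystallinity is not known in general, even for forms in characteristic $0$. We prove the mod $p$ statement in all ranks, and we determine which eigensystems of that regular weight come from the irregular one.

\subsection{Main results}

Let $X/\Z_p$ be a Harris--Taylor Shimura variety of signature $(1,n-1)$ with $n\ge3$. We assume that $p\ge5$ splits in the imaginary quadratic field and that the level is hyperspecial at $p$. Let $k$ be a large finite field of characteristic $p$. Let $\m$ be a generic non-Eisenstein eigensystem, $\rhobar$ its local Galois representation at $p$, and $W(\m)$ its set of modular Serre weights. We label automorphic bundles $\omega[\lambda]$ and Serre weights $F[\mu]$ by their Hodge--Tate weights. Precise definitions are in Section~\ref{sec:Sh}.

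\subsubsection{Irregular weights}
Let $\lambda\in\Z^n$ satisfy
\begin{equation}\label{eq:lambda}
\lambda_1=\lambda_2,\qquad \lambda_j-\lambda_{j+1}\ge 2\quad(2\le j<n),\qquad 3\le\lambda_1-\lambda_n\le p-2 .
\end{equation}
Then $\omega[\lambda]$ is the bundle of a holomorphic limit of discrete series. Reflecting $\lambda$ in the upper wall of the lowest alcove gives the regular weight
\[
\lambda^\sharp=(\lambda_n+p,\ \lambda_2,\dots,\lambda_{n-1},\ \lambda_1-p).
\]

\begin{theorem}\label{thm:main}
Let $\m$ be generic non-Eisenstein and let $\lambda$ satisfy \eqref{eq:lambda}. Consider the following statements.
\begin{enumerate}
\item[(a)] $\H^0(X_k,\omega[\lambda])_\m\neq0$.
\item[(b)] $F[\lambda^\sharp]\in W(\m)$, and $\rhobar$ has a crystalline lift with Hodge--Tate weights $\lambda$.
\end{enumerate}
Then \textnormal{(a)} implies \textnormal{(b)}. If $\lambda_1-\lambda_n\le p-2n+2$, they are equivalent.
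\end{theorem}

We do not assume that $\rhobar$ is ordinary, semisimple or $p$-distinguished, and the level does not change. For $U(2,1)$ the equivalence covers the Hodge--Tate weights $(c,c,c')$ with $3\le c-c'\le p-4$. In the range of the equivalence, the proof also computes $\dim\H^0(X_k,\omega[\lambda])_\m$ from the local Galois action on the \'etale cohomology of weight $\lambda^\sharp$ (Proposition~\ref{prop:key}). Corollary~\ref{cor:hecke} gives a version for the whole mod $p$ Hecke algebra, under a semisimplicity hypothesis.

\begin{remark}
The weight $\lambda^\sharp$ plays the role of weight $p$ in the classical theorem. We do not prove that its modularity follows from modularity in an arbitrary weight together with the local condition. That is a case of the weight part of Serre's conjecture in regular weight. We also do not treat weights with two entries differing by $1$, or coefficients modulo higher powers of $p$.
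\end{remark}

\subsubsection{Regular weights}
For generic regular weights we can start from any modular weight. A \emph{Wach lattice} of $\rhobar$ is a lattice in its $(\varphi,\Gamma)$-module on which $\Gamma$ acts trivially modulo the uniformizer. Its \emph{type} records the elementary divisors of $\varphi$ (Definition~\ref{def:wach}).

\begin{theorem}\label{thm:regular}
Let $\m$ be generic non-Eisenstein with $W(\m)\ne\emptyset$. Let $\mu\in\Z^n$ satisfy $0<\mu_j-\mu_{j+1}<p$, and suppose that $\mu_i-\mu_j$ has distance greater than $3n$ from $p\Z$ for all $i\ne j$. If $\rhobar$ has a Wach lattice of type $\mu$, then
\[
F[\mu]\in W(\m)\qquad\text{and}\qquad \H^0(X_k,\omega[\mu])_\m\neq0 .
\]
\end{theorem}

In particular, for such $\mu$ in the lowest alcove, $F[\mu]$ is modular if and only if $\rhobar$ has a crystalline lift of weight $\mu$. For definite unitary groups, results of this kind were obtained by automorphy lifting in \cite{BLGGT14}, \cite{LLHL19} and \cite{LLHLM}. Here no Taylor--Wiles hypothesis is needed.

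\subsection{The methods}

The idea of finding companion forms by comparing the Hodge filtration with Frobenius goes back to Faltings and Jordan \cite{FJ95}. The weight $\lambda^\sharp$ is outside the Fontaine--Laffaille range, so we use the prismatic cohomology $\M$ of $X$ with mod $p$ coefficients of that weight. There are three steps.

First we show that $\M$ has no torsion. Frobenius bounds the exponent of the torsion, as in work of Li and Liu \cite{LL}. The Sen operator of Bhatt and Lurie \cite{BL22} shows that this exponent is congruent to a difference of two Hodge--Tate weights. Under \eqref{eq:lambda} these two facts are incompatible. The same reasoning shows that $\M$ is built from a single Wach lattice $N$ of $\rhobar$, whose type is $\lambda$ or $\lambda^\sharp$. The use of the Sen operator to constrain such lattices comes from \cite{GL24}, \cite{Pha24} and \cite{BGK26}.

Second, we compute the graded de Rham complex of weight $\lambda^\sharp$ in characteristic $p$. The irregular bundle $\omega[\lambda]$ appears in it, one degree below the middle. For regular weights on $U(2,1)$, a similar term appears in the generalized BGG decomposition of \cite{Ort26b}.

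Third, we identify the irregular forms with the kernel of
\[
\H^0(X_k,\omega[\lambda^\sharp])_\m\longrightarrow \H^{n-1}_{\dR}(X_k,L[\lambda^\sharp])_\m .
\]
This map is the Verschiebung of $\M$ restricted to one generalized eigenspace of the Sen operator. Since $n\ge3$, the corresponding eigenspace for $N$ is a line. So the map has a kernel exactly when $N$ has type $\lambda$.

\subsection{Organization}
Section~\ref{sec:Sh} fixes notation and states the global results that we use. Section~\ref{sec:wach} treats Wach lattices, and Section~\ref{sec:prism} treats prismatic cohomology. We prove Theorem~\ref{thm:main} in Section~\ref{sec:irr} and Theorem~\ref{thm:regular} in Section~\ref{sec:reg}.

\section{The Shimura variety}\label{sec:Sh}

Put $d=n-1$. We assume $p>n$ and $p\ge5$, as is implied by the hypotheses of both theorems. We enlarge $k$ when necessary.

\subsection{Representation theoretic notation}

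Let $G=\GL_n$ and $M=\GL_1\times\GL_{n-1}$ over $k$.
\begin{itemize}
\item For $\nu\in\Z^n$, let $\nu^+$ be its weakly decreasing rearrangement. The symbol $\le$ denotes the dominance order, so comparable tuples have the same sum. We write $\nu\sim\mu$ if $\nu$ and $\mu$ agree modulo $p$ up to permutation.
\item For strictly decreasing $\mu$, let $V[\mu]\supseteq L[\mu]$ be the dual Weyl module and the simple module of $G$ with highest weight $\mu-(n-1,\dots,1,0)$. If $\mu_j-\mu_{j+1}\le p$ for all $j$, we call $\mu$ \emph{restricted} and put $F[\mu]=L[\mu]|_{\GL_n(\F_p)}$.
\item Put $\rho'=(0,n-1,\dots,2,1)$. If $\nu_2>\dots>\nu_n$, let $W[\nu]\supseteq L_M[\nu]$ be the dual Weyl module and the simple module of $M$ with highest weight $\nu-\rho'$.
\item Let $\mu^{(j)}=(\mu_j,\mu_1,\dots,\widehat{\mu_j},\dots,\mu_n)$.
\item Let $\n\subset\mathfrak{gl}_n$ be spanned by the elementary matrices $E_{j1}$ with $j\ge2$. For a $G$-module $V$, let $K^\bullet(V)=V\otimes\wedge^\bullet\n^\vee$ be the complex of $M$-modules computing $\H^*(\n,V)$. Let $K^\bullet(V)_i$ be the summand on which $\GL_1$ has weight $i$.
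\end{itemize}

\begin{lemma}\label{lem:kostant}
Every composition factor $L_M[\nu]$ of $\H^*(\n,L[\mu])$ satisfies $\nu^+\le\mu$ and $\nu\sim\mu$. The factors with $\nu^+=\mu$ are the $L_M[\mu^{(j)}]$. Each of these occurs once, in degree $n-j$.
\end{lemma}

\begin{proof}
If $\beta$ is a weight of $\wedge^\bullet\n^\vee$, then $\beta+\rho'$ lies in the convex hull of the permutations of $(n-1,\dots,0)$. So the weights of $K^\bullet(L[\mu])$, shifted by $\rho'$, lie in the convex hull of the permutations of $\mu$. This gives $\nu^+\le\mu$.

The vertex $\mu^{(j)}$ of this polytope arises exactly once, in degree $n-j$, so it survives in cohomology. Adding positive roots of $M$ to it increases its Euclidean length. Hence it gives the highest weight of a composition factor.

Finally, $(U\mathfrak g)^G$ acts on $\H^*(\n,-)$ through the Harish-Chandra map to $(U\,\mathrm{Lie}\,M)^M$, by the Casselman--Osborne argument (see \cite{PT02} for linkage in this setting). The characters of $(U\mathfrak g)^G$ separate the classes for $\sim$.
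\end{proof}

\subsection{The integral model}

Let $E$ be an imaginary quadratic field in which $p$ splits, and let $v\mid p$ be a place of $E$. We consider a unitary Shimura variety of signature $(1,n-1)$ as in \cite{HT01}, attached to a division algebra over $E$ that is split at $v$. We take the level neat and hyperspecial at $p$. The integral model $X$ over $\mathcal O_{E,v}=\Z_p$ is smooth and projective of relative dimension $d$. It carries a versal $p$-divisible group $\mathcal G$ of dimension one and height $n$ \cite[\S III.4]{HT01}.

The contravariant Dieudonn\'e module $\mathcal H$ of $\mathcal G$ has a Hodge filtration $0\to\omega\to\mathcal H\to\mathcal Q\to0$, with $\omega$ of rank one. The Gauss--Manin connection induces the Kodaira--Spencer isomorphism $\Omega^1_X\cong\omega\otimes\mathcal Q^\vee$. The pair $(\omega,\mathcal Q)$ defines an exact tensor functor from $M$-modules to vector bundles on $X_k$, which sends $\n^\vee$ to $\Omega^1$. We use the same symbol for a module and its bundle, except that the bundle of $W[\nu]$ is written $\omega[\nu]$.

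The dual of $\mathcal G[p]$ defines a $\GL_n(\F_p)$-torsor on the generic fiber. For a representation $V$ of this group over $k$, let $\H^j_\et(V)$ be the cohomology of $X_{\overline\Q_p}$ with coefficients in the associated local system. The spherical Hecke algebra $\mathbb T$ away from $p$ and the bad primes acts on all these cohomology groups. For a maximal ideal $\m$ with residue field $k$, put
\[
W(\m)=\{F[\mu] : \H^*_\et(F[\mu])_\m\ne0\}.
\]

\subsection{\'Etale and coherent cohomology}

We call $\m$ \emph{generic non-Eisenstein} if it has an associated representation $\rbar:\Gal_E\to\GL_n(k)$ that is absolutely irreducible and decomposed generic in the sense of \cite{CS17}. The second condition concerns one auxiliary prime $\ell\neq p$. We normalize $\rbar$ to be the representation realized in the cohomology of $X$, and we put $\rhobar=\rbar|_{\Gal_{E_v}}$. The cyclotomic character has Hodge--Tate weight $-1$. From now on $\m$ is generic non-Eisenstein.

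\begin{prop}\label{prop:etale}
Let $V$ be a representation of $\GL_n(\F_p)$ over $k$.
\begin{enumerate}
\item $\H^j_\et(V)_\m=0$ for $j\ne d$.
\item Every composition factor of the $\Gal_E$-module $\H^d_\et(V)_\m$ is $\rbar$.
\item If $\H^d_\et(L[\mu])_\m\neq0$, then $\rhobar$ has a crystalline lift with Hodge--Tate weights $\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
By the main theorem of \cite{CS17}, the localized mod $p$ cohomology of the $\GL_n(\F_p)$-cover is concentrated in degree $d$. It is a perfect complex over the self-injective ring $k[\GL_n(\F_p)]$, so it is a projective module. This proves (1), and shows that $V\mapsto\H^d_\et(V)_\m$ is exact.

It is therefore enough to consider $V=V[\mu]$ in (2) and (3). By (1), the localized cohomology of the integral dual Weyl module is torsion free and lifts $\H^d_\et(V[\mu])_\m$. After inverting $p$, its composition factors are $n$-dimensional lifts of $\rbar$, crystalline at $v$ with Hodge--Tate weights $\mu$ \cite[Prop.~VII.1.8, Thm.~VII.1.9]{HT01}. Compare the proof of \cite[Prop.~7.2.4]{Ort26a}.
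\end{proof}

We need one result on coherent cohomology. It is used only for the implication (b)$\Rightarrow$(a).

\begin{theorem}[{\cite[Theorem 2]{GK22}}]\label{thm:GK}
Put $\kappa=\nu-\rho'$. If $\H^0(X_k,\omega[\nu])\ne0$, then
\[
p(\kappa_1-\kappa_2)+\sum_{j=3}^n(\kappa_1-\kappa_j)\ge0 .
\]
\end{theorem}

The weight $(k_1,\dots,k_n)$ of \cite{GK22} is our $(\kappa_2,\dots,\kappa_n,\kappa_1)$.

\section{Wach lattices}\label{sec:wach}

The group $\Gamma=\Z_p^\times$ acts on $\Z_p[[q-1]]$ by $q\mapsto q^g$, and $\varphi(q)=q^p$. Put $\tilde p=\sum_{a\in\F_p}q^{[a]}$ and $x=\tilde p-p$. The ring of $\F_p^\times$-invariants is $A=\Z_p[[x]]$, and $(A,(\tilde p))$ is a prism with $A/\tilde p=\Z_p$ \cite[\S3.8]{BL22}. Let $\gamma=1+p\in\Gamma$. Then
\begin{equation}\label{eq:gamma}
\varphi(x)\in x\,\tilde p^{\,p-1}A^\times,\qquad \gamma(x)\equiv x-x^2 \pmod{p,x^3}.
\end{equation}
For the second formula, note that $\gamma(\tilde p)/\tilde p$ equals $1+p$ at $\tilde p=0$ and equals $1$ at $x=0$.

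Put $S=k[[x]]$, with $k$-linear actions of $\varphi$ and $\Gamma$. Fontaine's covariant functor, followed by taking $\F_p^\times$-invariants, is an exact equivalence $\rho\mapsto D(\rho)$ from representations of $\Gal_{\Q_p}$ over $k$ to \'etale $(\varphi,\Gamma/\F_p^\times)$-modules over $k((x))$.

\subsection{Weights and residues}

\begin{defn}\label{def:wach}
A \emph{Wach lattice} of $\rho$ is an $S$-lattice $N\subset D(\rho)$ that is stable under $\Theta=(\gamma-1)/x$. Put $N^*=S\varphi(N)$ and $\overline N=N/xN$. The \emph{type} of $N$ is the weakly decreasing tuple $(\mu_j)$ for which some basis $(e_j)$ of $N$ gives a basis $(x^{\mu_j}e_j)$ of $N^*$. The $\mu_j$ are the \emph{weights} of $N$, and their classes in $\F_p$ are its \emph{residues}.
\end{defn}

The weights lie in $[a,b]$ exactly when $x^bN\subseteq N^*\subseteq x^aN$. From \eqref{eq:gamma} we get, for $i\in\Z$,
\begin{equation}\label{eq:leibniz}
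\begin{aligned}
\Theta(x^im)&\equiv x^i(\Theta-i)m \pmod{x^{i+1}N} &&(m\in N),\\
\Theta(x^iy)&\equiv -i\,x^iy \pmod{x^{i+1}N^*} &&(y\in N^*).
\end{aligned}
\end{equation}
The second line uses $\Theta\varphi=x^{p-1}\varphi\Theta$. In particular $\Theta$ acts on $\overline N$. Let $\overline N_r$ be its generalized eigenspace for the class of $r$.

Let $C_i(N)$ be the image of $N\cap x^{-i}N^*$ in $\overline N$. This is an increasing filtration, functorial in $N$, and $\dim C_i/C_{i-1}$ is the multiplicity of the weight $i$.

\begin{lemma}\label{lem:conj}
We have $(\Theta-i)C_i(N)\subseteq C_{i-1}(N)$. Hence the residues of $N$ are the eigenvalues of $\Theta$ on $\overline N$, with multiplicities.
\end{lemma}

\begin{proof}
If $m\in N\cap x^{-i}N^*$, then $(\Theta-i)m\in N\cap x^{1-i}N^*$ by \eqref{eq:leibniz}.
\end{proof}

If all weights are at most $b$, multiplication by $x^b$ induces the \emph{Verschiebung}
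\begin{equation}\label{eq:psi}
\psi:\overline N\to N^*/xN^*,\qquad \ker\psi=C_{b-1}(N).
\end{equation}

\begin{lemma}\label{lem:sub}
Let $0\to\rho_1\to\rho\to\rho_2\to0$ be exact, and let $N$ be a Wach lattice of $\rho$ with weights in $[a,b]$. Then $N_1=N\cap D(\rho_1)$ and $N_2=N/N_1$ are Wach lattices with weights in $[a,b]$. The sequence $0\to N_1^*\to N^*\to N_2^*\to0$ is exact. The multiset of residues and the sum of the weights are additive.
\end{lemma}

\begin{proof}
Exactness holds because $\varphi:S\to S$ is flat. The inclusions $x^bN\subseteq N^*\subseteq x^aN$ therefore pass to $N_1$ and $N_2$. Additivity follows from Lemma~\ref{lem:conj} and from taking determinants.
\end{proof}

We call a subset $\Sigma\subseteq\F_p$ \emph{$s$-separated} if $\Sigma\cap(\Sigma-e)=\emptyset$ for $1\le e\le s$. The next lemma is an analogue of the uniqueness of Deligne's canonical extension.

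\begin{lemma}[Rigidity]\label{lem:rigid}
Let $N$ and $N'$ be Wach lattices of $\rho_1$ and $\rho_2$. Suppose that the weights of $N$ are at least $a$ and those of $N'$ are at most $b$. Let $f:\rho_1\to\rho_2$ be non-zero, and let $e\in\Z$ be least with $x^ef(N)\subseteq N'$.
\begin{enumerate}
\item We have $(p-1)e\le b-a$.
\item Suppose that $b-a<(s+1)(p-1)$ and that the residues of $N$ and $N'$ lie in one $s$-separated set. Then $f(N)\subseteq N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi$ is faithfully flat, $pe$ is the least integer with $x^{pe}f(N^*)\subseteq N'^*$. On the other hand $x^{e+b-a}f(N^*)\subseteq x^bN'\subseteq N'^*$. This proves (1).

The map $x^ef:\overline N\to\overline{N'}$ is non-zero, and it intertwines $\Theta-e$ with $\Theta$. So $r-e$ is a residue of $N'$ for some residue $r$ of $N$. In (2) we have $e\le s$ by (1), so separation forces $e\le0$.
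\end{proof}

\subsection{Crystalline lifts}

Let $\mathcal O$ be the ring of integers in a finite extension of $\Q_p$. By \cite[\S\S II--III]{Ber04}, after taking $\F_p^\times$-invariants, $\mathcal O$-lattices in crystalline representations correspond to \emph{Wach modules}. These are finite free $A\otimes\mathcal O$-modules $\mathbf N$ with an isomorphism $\varphi^*\mathbf N[1/\tilde p]\cong\mathbf N[1/\tilde p]$ and a commuting action of $\Gamma/\F_p^\times$ that is trivial modulo $x$. The Hodge--Tate weights are the exponents of the elementary divisors of $\varphi$ at $\tilde p$. The second part of the next lemma is essentially due to Wach \cite{Wac97}.

\begin{lemma}\label{lem:lift}
Let $\rho$ have dimension $r$, and let $\mu_1\ge\dots\ge\mu_r$.
\begin{enumerate}
\item If $\rho$ has a crystalline lift with Hodge--Tate weights $\mu$, then it has a Wach lattice whose type $\nu$ has entries in $[\mu_r,\mu_1]$, has the same sum as $\mu$, and satisfies $\nu\sim\mu$.
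\item If $\mu_1-\mu_r\le p-2$, then $\rho$ has such a lift if and only if it has a Wach lattice of type $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By twisting we may assume $\mu_r=0$.

For (1), let $\mathbf N$ be the Wach module of the lift and $N$ its reduction. The module $\mathbf N/\varphi^*\mathbf N$ is $p$-torsion free and killed by $\tilde p^{\mu_1}$, and $\det\varphi$ is a unit times $\tilde p^{\sum\mu_j}$. This gives the range and the sum of the weights of $N$. The element $\gamma$ acts trivially on $\varphi^*\mathbf N/\tilde p$, and by $1+p$ on $\tilde pA/\tilde p^2A$. So its eigenvalues on $\mathbf N/\tilde p$ are the $(1+p)^{-\mu_j}$. As $x\equiv-p$ modulo $\tilde p$, the eigenvalues of $\Theta$ there are
\[
\frac{1-(1+p)^{-\mu_j}}{p}\equiv\mu_j\pmod p .
\]
Thus $\nu\sim\mu$ by Lemma~\ref{lem:conj}. If $\mu_1<p$ this forces $\nu=\mu$, which is one direction of (2).

Conversely let $N$ have type $\mu$. On $N^*/x^{p-1}N^*$, the operator $\Theta$ kills the image of $\varphi(N)$. It is invertible on the complementary subspace $xN^*/x^{p-1}N^*$, by \eqref{eq:leibniz}. For $i\le p-1$, the module $\Fil^i=N^*\cap x^iN$ is stable under $\Theta$ and contains $x^{p-1}N^*$. Hence $\Fil^i$ and $\Fil^i\cap\varphi(N)$ have the same image in $N^*/xN^*$. It follows that $N$ has a basis with $\varphi(e_j)\in x^{\mu_j}N$. The matrix of $\varphi$ is then $\overline Y\operatorname{diag}(x^{\mu_j})$, and $\overline Y$ is invertible by comparing determinants.

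Lift $\overline Y$ to $Y\in\GL_r(A\otimes W(k))$ and put $P=Y\operatorname{diag}(\tilde p^{\mu_j})$. For $g\in1+p\Z_p$ we have $Pg(P)^{-1}\equiv1$ modulo $x$. By \eqref{eq:gamma} and $\mu_1<p-1$, the map
\[
U\longmapsto P\,\varphi(U)\,g(P)^{-1}
\]
is a contraction on the matrices congruent to $1$ modulo $x$. It has a unique fixed point, both over $A\otimes W(k)$ and over $S$. These fixed points define a continuous group action commuting with $\varphi$, and hence a Wach module lifting $N$. Its Hodge--Tate weights are $\mu$.
\end{proof}

\section{The prismatic realization}\label{sec:prism}

\subsection{$F$-gauges}\label{sec:gauges}

Let $\cF$ be a perfect prismatic $F$-gauge over $\Z_p$ with coefficients in $k$. We recall what we need from \cite[\S\S3.5--3.8]{BL22} and \cite[\S\S5.3, 5.5, 6.3, 6.5]{Bha22}. Let $R=S[u,t]/(ut-x)$, with $\deg u=1$ and $\deg t=-1$. Quotients of complexes are derived.

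\begin{enumerate}
\item[(F1)] Evaluating $\cF$ on the Rees algebra of $(A,(\tilde p))$ gives a perfect complex $F=\bigoplus F^i$ of graded $R$-modules. The complex $\M=F[1/u]_0$ is the value of the underlying crystal on $A$, and $F[1/t]_0=\varphi^*\M$. Their identification after inverting $x$ is the Frobenius. The module $\H^j(\M)[1/x]$ is $D(-)$ of the $j$th cohomology of the \'etale realization.

\item[(F2)] Put $\gr^i=(F\otimes^L_Rk)_i$. Then $F/u$ is the decreasing Hodge filtration on $\dR=\varphi^*\M/x$, and $F/t$ is the increasing conjugate filtration on $\HT=\M/x$. Both are finite and have graded pieces $\gr^i$.

\item[(F3)] The modules $\H^j(\M)$ and $\H^j(\HT)$ carry a natural operator $\Theta$ with $x\Theta=\gamma-1$ and $\Theta(xm)=\gamma(x)\Theta(m)+\Theta(x)m$. The sequence
\[
0\to\H^j(\M)/x\to\H^j(\HT)\to\H^{j+1}(\M)[x]\to0
\]
is equivariant if the last term is given the operator $\Theta-1$.

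\item[(F4)] The operator $\Theta$ acts on the spectral sequence of the conjugate filtration. Its only eigenvalue on $\H^*(\gr^i)$ is $i$.
\end{enumerate}

Let us match (F3) and (F4) with their usual form. The cohomology modules are comodules over the Hopf algebroid of the flat cover of the prismatization of $\Z_p$ given by $A$. The map of prisms $A\to A/x=\Z_p$ is $\gamma$-invariant. So $\gamma-1$, as a linear form on this algebroid, is uniquely divisible by $x$. This defines $\Theta$ on every comodule; compare \cite{Liu25}. The shift by $1$ in (F3) comes from the twist by the ideal $(\tilde p)$.

On the Hodge--Tate locus $x=-p$, and $\gamma$ acts as $(1+p)^{\Theta_{\mathrm{Sen}}}$ \cite[\S3.7]{BL22}. So $\Theta=-\Theta_{\mathrm{Sen}}$ modulo $p$. Then (F4) is the statement that the Sen operator preserves the conjugate filtration and has eigenvalue $-i$ on its $i$th graded piece \cite[\S6.5]{Bha22}, \cite{Pha24}.

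Suppose now that $\gr^i=0$ for $i\notin[a,b]$. The minimal graded free resolution of $F$ has its generators in degrees $a,\dots,b$. Hence $F^a=\varphi^*\M$ and $F^b=\M$. After inverting $x$, the maps
\begin{equation}\label{eq:ut}
u^{b-a}:\varphi^*\M\to\M,\qquad t^{b-a}:\M\to\varphi^*\M
\end{equation}
are $x^{-a}$ times the Frobenius and $x^b$ times its inverse. Both of their composites are $x^{b-a}$. For a generator $e$ of degree $i$ we have $t^{b-a}u^{b-i}e=x^{b-i}t^{i-a}e$. So the reduction of $t^{b-a}$ modulo $x$ is the composite
\begin{equation}\label{eq:factor}
\HT\longrightarrow\gr^b=\Fil^b\dR\longrightarrow\dR .
\end{equation}

\subsection{Vanishing of torsion}

\begin{prop}\label{prop:torsion}
Suppose that $\gr^i=0$ for $i\notin[a,b]$, that $b-a<(s+1)(p-1)$, and that the classes of the $i$ with $\gr^i\ne0$ lie in an $s$-separated set $\Sigma$. Then every $\H^j(\M)$ is free over $S$. It is a Wach lattice with weights in $[a,b]$ and residues in $\Sigma$.
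\end{prop}

\begin{proof}
By (F4), the eigenvalues of $\Theta$ on $\H^*(\HT)$ lie in $\Sigma$. Let $T$ be the torsion submodule of $\H^j(\M)$, and suppose that it has exponent $e\ge1$. Then $\varphi^*T$ has exponent $pe$. By \eqref{eq:ut}, multiplication by $x^{b-a}$ on $\varphi^*T$ factors through $T$. So $pe\le e+b-a$, which gives $e\le s$.

By (F3), the eigenvalues of $\Theta$ on $T/xT$ and of $\Theta-1$ on $T[x]$ lie in $\Sigma$. The non-zero map $x^{e-1}:T/xT\to T[x]$ intertwines $\Theta-e$ with $\Theta-1$. Hence $\Sigma$ meets $\Sigma-e$, a contradiction. So $T=0$. The remaining assertions follow from \eqref{eq:ut}, (F3) and Lemma~\ref{lem:conj}.
\end{proof}

Several of the $i$ are allowed to have the same class modulo $p$. This is what makes irregular weights accessible.

\subsection{Automorphic $F$-gauges}

Prismatic Dieudonn\'e theory attaches to $\mathcal G$ a vector bundle $F$-gauge of rank $n$ on the $p$-adic completion of $X$ \cite{ALB23}, \cite{GL23}. Its de Rham realization is $\mathcal H$ with its filtration and connection. Its frame bundle attaches an $F$-gauge with coefficients in $k$ to every $G$-module $V$ defined over $\F_p$.

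The pushforward of this $F$-gauge to $\Z_p$ is perfect \cite[Prop.~B.0.1]{Hau24}. The prime-to-$p$ Hecke correspondences are finite \'etale and preserve $\mathcal G$, so $\mathbb T$ acts on it. Its endomorphism algebra is finite dimensional \cite[\S6.5]{Bha22}, so its localization at $\m$ is a direct summand. We denote this summand by $\cF(V)$.

The \'etale realization of $\cF(V)$ has cohomology $\H^*_\et(V)_\m$ \cite[Thm.~6.1]{GR24}. Its Hodge filtration is the one on de Rham cohomology with coefficients \cite[\S\S2.5, 5.3]{Bha22}, \cite{Hau24}. By the Kodaira--Spencer isomorphism, the associated graded of the de Rham complex is the complex of bundles attached to $K^\bullet(V)$. Thus
\begin{equation}\label{eq:higgs}
\gr^i\cF(V)=R\Gamma(X_k,K^\bullet(V)_i)_\m .
\end{equation}

\begin{cor}\label{cor:conc}
Suppose that $\cF(V)$ satisfies the hypotheses of Proposition~\ref{prop:torsion}.
\begin{enumerate}
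\item The complexes $\M$, $\HT$ and $\dR$ are concentrated in degree $d$. The module $\H^d(\M)$, which we again denote by $\M$, is a Wach lattice of $\H^d_\et(V)_\m$.
\item If $\gr^{i'}=0$ for all $i'\neq i$ congruent to $i$ modulo $p$, then $\gr^i$ is concentrated in degree $d$, and the conjugate filtration identifies $\H^d(\gr^i)$ with $\overline\M_i$.
\item If $\M\ne0$, then $\rhobar$ has exactly one Wach lattice $N$ with weights in $[a,b]$ and residues in $\Sigma$, and $\M$ is a successive extension of copies of $N$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Propositions~\ref{prop:torsion} and~\ref{prop:etale}(1). For (2), take the generalized eigenspace for $i$ in the conjugate spectral sequence. For (3), intersect $\M$ with a composition series of the $\Gal_E$-module $\H^d_\et(V)_\m$. By Proposition~\ref{prop:etale}(2) and Lemma~\ref{lem:sub}, each graded piece is a Wach lattice of $\rhobar$ of the stated kind. Lemma~\ref{lem:rigid}(2), applied to the identity, gives uniqueness.
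\end{proof}

\section{The weight part of Serre's conjecture: irregular weights}\label{sec:irr}

Fix $\lambda$ satisfying \eqref{eq:lambda}. Throughout this section put
\[
\mu=\lambda^\sharp,\qquad V=L[\mu],\qquad c=\lambda_1=\mu_2,\qquad a=\mu_n=c-p,\qquad b=\mu_1=\lambda_n+p .
\]
The tuple $\mu$ is strictly decreasing and restricted.

\subsection{The graded de Rham complex}

\begin{lemma}\label{lem:two}
Let $\xi$ be weakly decreasing with entries in $[a,b]$. If $\xi\sim\lambda$ and $\sum\xi_j=\sum\lambda_j$, then $\xi=\lambda$ or $\xi=\mu$.
\end{lemma}

\begin{proof}
Up to order, the entries of $\xi$ are $\lambda_j+p\epsilon_j$ with $\epsilon_j\in\{-1,0,1\}$. The value $1$ is possible only for $j=n$, and the value $-1$ only for $j\le2$. Moreover $\sum\epsilon_j=0$.
\end{proof}

Since $\lambda$ is not strictly decreasing, the linkage principle gives $V=V[\mu]$.

\begin{prop}\label{prop:koszul}
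The complex $K^\bullet(V)_i$ is exact unless $i=\mu_j$ for some $j$. In that case its cohomology is concentrated in degree $n-j$. For $j\neq2$ it is $L_M[\mu^{(j)}]$. For $j=2$ it is an $M$-module $Z$ in an exact sequence
\begin{equation}\label{eq:Z}
0\to W[\lambda]\to Z\to L_M[\mu^{(2)}]\to0 .
\end{equation}
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:kostant} and~\ref{lem:two}, the only possible composition factor of $\H^*(\n,V)$ besides the $L_M[\mu^{(j)}]$ is $L_M[\lambda]$. So it remains to study the summand $B^\bullet$ of $K^\bullet(V)_c$ in the $M$-linkage class of $\lambda$.

The weight $\lambda$ lies in the lowest alcove for $M$, and
\[
\nu=\mu^{(2)}=(c,\ \lambda_n+p,\ \lambda_3,\dots,\lambda_{n-1},\ \lambda_2-p)
\]
is its reflection in the upper wall of that alcove. So $W[\lambda]$ is simple, and $W[\nu]$ has the two composition factors $L_M[\nu]$ and $W[\lambda]$, each once \cite[II.6.13, II.7.18]{Jan03}.

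Let $\xi$ have the same sum as $\mu$. By the branching rule and Pieri's rule, the multiplicity of the character of $W[\xi]$ in that of $K^j(V)$ is the number of subsets $J\subseteq\{2,\dots,n\}$ with $|J|=j$ and
\[
\mu_{i-1}\ \ge\ \xi_i+\mathbf 1_J(i)\ >\ \mu_i\qquad(2\le i\le n).
\]
Such a $\xi$ satisfies $\xi^+\le\mu$, as in the proof of Lemma~\ref{lem:kostant}. By Lemma~\ref{lem:two}, only $\xi=\nu$ and $\xi=\lambda$ contribute to $B^\bullet$. For $\xi=\nu$ the only solution is $J=\{3,\dots,n\}$. For $\xi=\lambda$ the solutions are $\{2,\dots,n-1\}$ and $\{2,\dots,n\}$. Hence $B^\bullet$ has just two terms, with
\[
[B^{d-1}]=[L_M[\nu]]+2[W[\lambda]],\qquad B^d=W[\lambda].
\]

Since $\mu$ is restricted, $V$ is simple as a module for the Lie algebra \cite[II.3.15]{Jan03}. It is therefore generated under $\n$ by its top $\GL_1$-weight space. So $\H^d(\n,V)=V/\n V\otimes\wedge^d\n^\vee$ has only the $\GL_1$-weight $b$. As $b\ne c$, the map $B^{d-1}\to B^d$ is surjective. Its kernel $Z$ has the composition factors $L_M[\nu]$ and $W[\lambda]$.

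It remains to see that $W[\lambda]$ is a submodule of $Z$. The module $B^{d-1}$ is isomorphic to its contravariant dual, because $V$ and $\wedge^{d-1}\n^\vee$ are. Since it has $W[\lambda]$ as a quotient, it has $W[\lambda]$ as a submodule. If this submodule lies in $Z$ we are done. Otherwise $B^{d-1}=Z\oplus W[\lambda]$. Then $Z$ is self-dual by the Krull--Schmidt theorem. A self-dual module of length two with distinct factors is semisimple, so \eqref{eq:Z} holds in this case too.
\end{proof}

\begin{lemma}\label{lem:vanish}
If $\lambda_1-\lambda_n\le p-2n+2$, then $\H^0(X_k,\omega[\lambda])=\H^0(X_k,Z)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Z} it is enough to show that $\omega[\mu^{(2)}]$ has no non-zero section. For $\kappa=\mu^{(2)}-\rho'$ we have
\[
\kappa_1-\kappa_2=c-\lambda_n-p+n-1\le-(n-1),\qquad \kappa_1-\kappa_n=p+1 .
\]
For $3\le j<n$ we have $\kappa_1-\kappa_j=c-\lambda_j+n+1-j\le c-\lambda_n+1<p$. The expression in Theorem~\ref{thm:GK} is thus at most $-(n-1)p+(n-2)p+1<0$.
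\end{proof}

\subsection{Companion forms}

We apply Section~\ref{sec:prism} to $\cF(V)$. By Proposition~\ref{prop:koszul} and \eqref{eq:higgs}, we have $\gr^i=0$ unless $i$ is one of
\[
b>c>\lambda_3>\dots>\lambda_{n-1}>a .
\]
By \eqref{eq:lambda}, the set $\Sigma=\{\lambda_j\bmod p\}$ is $1$-separated, and
\[
b-a=2p-(\lambda_1-\lambda_n)<2(p-1).
\]
So Corollary~\ref{cor:conc} applies with $s=1$. It gives a Wach lattice $\M$ of $\H^d_\et(F[\mu])_\m$. By Lemma~\ref{lem:rigid}, $\M$ is determined by the action of $\Gal_{\Q_p}$ on this space.

\begin{prop}\label{prop:key}
There is a Hecke equivariant isomorphism
\[
\H^0(X_k,Z)_\m\ \cong\ \ker\bigl(\psi:\overline\M_b\to\M^*/x\M^*\bigr).
\]
The dimension of this space is the multiplicity of $\lambda_n$ among the weights of $\M$.
\end{prop}

\begin{proof}
We have $\H^j(\gr^c)=\H^{j-d+1}(X_k,Z)_\m$. We claim that
\begin{equation}\label{eq:low}
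\H^j(\gr^i)=0\qquad\text{for } i\ne c\text{ and } j<d .
\end{equation}
If $i\notin\{a,c\}$, this is Corollary~\ref{cor:conc}(2). The generalized eigenspace for $c$ in the conjugate spectral sequence involves only $\gr^a$ and $\gr^c$. It gives an exact sequence
\[
\H^{j-1}(\gr^c)\to\H^j(\gr^a)\to\H^j(\HT).
\]
For $j<d$ the first term is a coherent cohomology group of negative degree, and the last term vanishes by Corollary~\ref{cor:conc}(1). This proves \eqref{eq:low}.

Now consider the Hodge filtration. The complex $\gr^c$ is the first step of $\dR/\Fil^b$. By \eqref{eq:low}, the quotient by this step has no cohomology in degrees less than $d$. Therefore
\[
\H^{d-1}(\dR/\Fil^b)=\H^{d-1}(\gr^c)=\H^0(X_k,Z)_\m .
\]
Since $\H^{d-1}(\dR)=0$, we obtain an exact sequence
\[
0\to\H^0(X_k,Z)_\m\to\H^d(\gr^b)\to\H^d(\dR).
\]

By Corollary~\ref{cor:conc}(2), the map $\HT\to\gr^b$ identifies $\overline\M_b$ with $\H^d(\gr^b)$. By \eqref{eq:factor}, the last arrow then becomes $\psi$. Finally, by \eqref{eq:psi} and Lemma~\ref{lem:conj}, the dimension of the kernel counts the weights of $\M$ that are congruent to $b$ and smaller than $b$. The only such integer in $[a,b]$ is $\lambda_n$.
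\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under (a) we have $\H^0(X_k,Z)_\m\ne0$ by \eqref{eq:Z}, so $\M\neq0$ by Proposition~\ref{prop:key}. The condition $\M\ne0$ means exactly that $F[\mu]\in W(\m)$, which is also part of (b). So we may assume it.

Let $N$ be the Wach lattice of $\rhobar$ from Corollary~\ref{cor:conc}(3). By Proposition~\ref{prop:etale}(3), $\rhobar$ has a crystalline lift of weight $\mu$. By uniqueness, $N$ is the lattice attached to this lift in Lemma~\ref{lem:lift}(1). Lemma~\ref{lem:two} then shows that $N$ has type $\lambda$ or $\mu$. In either case $\overline N_b$ is a line, because $\lambda_n$ occurs only once in $\lambda$.

Recall that $\M$ is a successive extension of copies of $N$. This induces compatible filtrations on $\overline\M_b$ and on $\M^*/x\M^*$, by Lemma~\ref{lem:sub}. If $N$ has type $\mu$, then $\psi$ is injective on $\overline N_b$, and hence on $\overline\M_b$. If $N$ has type $\lambda$, then $\psi$ vanishes on $\overline N$, so the first step of the filtration gives a line in the kernel on $\overline\M_b$. By Proposition~\ref{prop:key},
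\[
\H^0(X_k,Z)_\m\ne0\iff N\text{ has type }\lambda .
\]

Any Wach lattice of $\rhobar$ of type $\lambda$ has weights in $[a,b]$ and residues in $\Sigma$, so it equals $N$. By Lemma~\ref{lem:lift}(2), the right-hand condition therefore holds if and only if $\rhobar$ has a crystalline lift of weight $\lambda$. This proves (a)$\Rightarrow$(b). The converse follows from Lemma~\ref{lem:vanish}.
\end{proof}

\subsection{Hecke algebras}

Put $H=\H^d_\et(F[\mu])_\m$, assumed non-zero, and let $T$ be the image of $\mathbb T$ in $\mathrm{End}_k(H)$. Consider the following hypothesis: $H\cong r_T\otimes_TY$ for a lift $r_T:\Gal_E\to\GL_n(T)$ of $\rbar$ and a $T$-module $Y$. It holds if the localized cohomology of weight $\mu$ in characteristic $0$ is a semisimple Galois representation \cite[\S5]{Sch18}. We use it only in the next statement.

\begin{cor}\label{cor:hecke}
Under this hypothesis there is an ideal $J\subseteq T$ with $\H^0(X_k,Z)_\m\cong Y[J]$, such that $(r_T\bmod J)|_{\Gal_{\Q_p}}$ is torsion crystalline with Hodge--Tate weights in $[\lambda_n,\lambda_1]$. In particular, the Galois representation over the Hecke algebra of $\H^0(X_k,\omega[\lambda])_\m$ is Fontaine--Laffaille.
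\end{cor}

\begin{proof}
By Lemmas~\ref{lem:sub} and~\ref{lem:rigid}, each $\Gal_{\Q_p}$-subquotient of a power of $H$ has exactly one Wach lattice with weights in $[a,b]$ and residues in $\Sigma$. This defines an exact functor $N(-)$. It applies to $r_T$, since $Y$ is faithful. Put $N_T=N(r_T)$. Then $N(r_T\otimes Y')=N_T\otimes_TY'$ for every finite $T$-module $Y'$. By exactness, $\overline N_T$ and $N_T^*/xN_T^*$ are flat over $T$, hence free. The summand $(\overline N_T)_b$ has rank one.

Let $J$ be generated by the coordinates of the image under $\psi$ of a generator of $(\overline N_T)_b$. The kernel in Proposition~\ref{prop:key} is then $Y[J]$. The lattice $N_T/JN_T$ does not have the weight $b$, so each of its weights congruent to $\lambda_j$ is at most $\lambda_j$. Its residues and the sum of its weights are those of $\dim_k(T/J)$ copies of $\lambda$. Hence all its weights are entries of $\lambda$, and Lemma~\ref{lem:lift}(2) applies.
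\end{proof}

\section{The weight part of Serre's conjecture: regular weights}\label{sec:reg}

\subsection{Lowering the weight within a linkage class}

\begin{prop}\label{prop:lower}
Let $\eta$ be strictly decreasing with $\eta_1-\eta_n<(s+1)(p-1)$. Suppose that the classes of the $\eta_j$ modulo $p$ are distinct and form an $s$-separated set. If $\H^d_\et(L[\eta])_\m\ne0$, then $\rhobar$ has a Wach lattice whose type $\nu$ satisfies $\nu\le\eta$, $\nu\sim\eta$, and
\[
\H^d_\et(L[\nu])_\m\ne0,\qquad \H^0(X_k,\omega[\nu])_\m\ne0 .
\]
\end{prop}

\begin{proof}
Consider the strictly decreasing $\nu\le\eta$ with $\nu\sim\eta$ such that $R\Gamma(X_k,L_M[\nu^{(j)}])_\m\ne0$ for some $j$. There is at least one, by Lemma~\ref{lem:kostant} and \eqref{eq:higgs}, because $\cF(L[\eta])\ne0$. Choose $\nu$ minimal.

We now work with $\cF(L[\nu])$. By Lemma~\ref{lem:kostant} and minimality,
\[
\gr^{\nu_j}=R\Gamma(X_k,L_M[\nu^{(j)}])_\m[j-n],
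\]
and all other $\gr^i$ vanish. By Corollary~\ref{cor:conc}(2), each $\gr^{\nu_j}$ is concentrated in degree $d$. So the graded complex $F$ is a non-zero free $R$-module placed in degree $d$, with generators in degrees among the $\nu_j$. Thus $\M\ne0$, and every weight of $\M$ is an entry of $\nu$. By Lemma~\ref{lem:conj},
\begin{equation}\label{eq:exactweights}
\overline\M_{\nu_j}\subseteq C_{\nu_j}(\M),\qquad \overline\M_{\nu_j}\cap C_{\nu_j-1}(\M)=0 .
\end{equation}

In particular $\H^d_\et(L[\nu])_\m\neq0$. Let $N$ be as in Corollary~\ref{cor:conc}(3). By Proposition~\ref{prop:etale}(3), Lemma~\ref{lem:lift}(1) and uniqueness, each $\overline N_{\nu_j}$ is a line. The lattice $N$ is a quotient of $\M$, so it inherits the first property in \eqref{eq:exactweights}. It is also a saturated sublattice of $\M$, so it inherits the second. Hence $N$ has type $\nu$. Finally,
\[
0\neq\overline\M_{\nu_1}=\H^0(X_k,L_M[\nu])_\m\subseteq\H^0(X_k,\omega[\nu])_\m. \qedhere
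\]
\end{proof}

\subsection{Changing the linkage class}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
The hypothesis on $\mu$ forces $p>3n^2$. Let $N$ be a Wach lattice of type $\mu$, and choose $F[\sigma]\in W(\m)$. By Proposition~\ref{prop:etale}(3) and Lemma~\ref{lem:lift}(1), there is a Wach lattice $P$ of $\rhobar$ with weights in $[\sigma_n,\sigma_1]$ and residues $\sigma\bmod p$. Replacing $P$ by $xP$ adds $p-1$ to all its weights, and adding $p-1$ to all entries of $\sigma$ does not change $F[\sigma]$. So we may assume that $P\subseteq N$ and $P\not\subseteq xN$.

Lemma~\ref{lem:rigid}(1) for $P\to N$ gives $\sigma_n\le\mu_1$. Let $e\ge0$ be least with $x^eN\subseteq P$. The same lemma for $N\to P$ gives
\begin{equation}\label{eq:ebound}
(p-1)e\ \le\ \sigma_1-\mu_n\ \le\ (\sigma_1-\sigma_n)+(\mu_1-\mu_n)\ \le\ 2dp,
\end{equation}
so $e\le2d$.

Consider the Wach lattices $P_i=P+x^iN$, which run from $P_0=N$ to $P_e=P$. We have $xP_i\subseteq P_{i+1}\subseteq P_i$. By \eqref{eq:leibniz}, the residues of $P_{i+1}$ are obtained by lowering some of those of $P_i$ by $1$. Hence $\sigma+\epsilon\sim\mu$ for some $\epsilon\in\{0,\dots,e\}^n$.

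Since $e<3n$, the weights $\sigma$ and $\sigma+\epsilon$ lie in the same open alcove. Put $\zeta=(-\epsilon)^+$, and let $U$ be the simple $G$-module of highest weight $\zeta$. By the translation principle \cite[II.7.15]{Jan03}, $L[\sigma]$ is a direct summand of $L[\sigma+\epsilon]\otimes U$. By Steinberg's tensor product theorem, this tensor product has the same restriction to $\GL_n(\F_p)$ as $L[\eta]$, where
\[
\eta=\sigma+\epsilon+p\zeta\sim\mu .
\]
Therefore $\H^d_\et(L[\eta])_\m\ne0$. Moreover $\eta_1-\eta_n\le dp+ep<(3d+1)(p-1)$. Proposition~\ref{prop:lower} applies with $s=3d$. Let $N'$ be the lattice it provides and $\nu$ its type.

The weights of $N'$ lie in $[\eta_n,\eta_1]\subseteq[\sigma_n-pe,\ \sigma_1+e]$. Using \eqref{eq:ebound} we find
\[
\eta_1-\mu_n\le2dp+e,\qquad
\mu_1-\eta_n\le(\mu_1-\sigma_n)+(\sigma_1-\mu_n)+e\le2dp+e .
\]
Both bounds are less than $(3d+1)(p-1)$. Lemma~\ref{lem:rigid}(2), applied in both directions, gives $N=N'$. Hence $\nu=\mu$, and the theorem follows.
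\end{proof}

\end{document}
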